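\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{gctheorem}{Theorem (abelian group configuration)}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Qb{\overline{\mathbb{Q}}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}

\title{An inverse theorem for algebraic equations over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
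\end{center}

{\it\small
We prove an inverse theorem, with polynomial bounds, for every non-degenerate algebraic equation over a finite field of large characteristic. The variables may range over varieties of any dimension. A bounded function affects the number of solutions only if it correlates with a character of a commutative algebraic group, evaluated at an algebraic function. As applications, we describe dense sets with a small image under a rational map, and we determine, up to constants, all inequalities between the sizes of the images of a large set $A\subseteq\F_p$ under rational functions.
}

\tableofcontents

\section{Introduction}

Given a rational function $R$ in $n$ variables and a set $A\subseteq\F_p$, write
\[
R(A):=\{R(a_1,\dots,a_n) ~:~ a_1,\dots,a_n\in A\},
\]
where tuples at which $R$ is undefined are omitted. Semchankau and Shkredov \cite{SS} proposed a structure theory for the sets $A$ with small $R(A)$, where $R$ involves both ring operations. They treated dense sets and the functions $R=x_1^{r_1}+\dots+x_n^{r_n}$, and showed that the near-extremal sets come from intersections of preimages of additively structured sets. Shao \cite{Shao} determined the least size of $\max(|A+A|,|AA|)$ for dense $A$ by a related method.

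In both papers the relevant group is visible in the expression, and Fourier analysis on it starts the argument. A general expression, over $\F_p$ or over a ring such as $M_N(\F_p)$, comes with no group.

\subsection{Main question}

Let $Z$ be an irreducible variety over $\Q$ with dominant morphisms $\pi_i:Z\to X_i$, $i=1,2,3$. We call these data a \emph{triple} if the morphisms are pairwise independent, that is, if the image of $Z$ in $X_i\times X_j$ has dimension $\dim X_i+\dim X_j$ for $i\ne j$. For functions $f_i:X_i(\F_q)\to\C$ put
\[
\Lambda(f_1,f_2,f_3):=q^{-\dim Z}\sum_{z\in Z(\F_q)}f_1(\pi_1z)f_2(\pi_2z)f_3(\pi_3z).
\]
An equation in $k\ge3$ variables, any $k-1$ of which are independent, gives a triple once $k-2$ variables are grouped together. Examples are irreducible polynomial equations involving all their variables, the pattern $x,x+y,x+y^2$, and multiplication in a connected algebraic group.

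Which functions $f_1$ can make $\Lambda$ large? For $x+y+z=0$ they are those that correlate with an additive character, and for $xyz=1$ those that correlate with a multiplicative one. Other equations require other functions. If $Z$ consists of the collinear triples of points on an elliptic curve $E$ and the $\pi_i$ are the abscissae, one must allow $x\mapsto\sum_P\chi(P)$, where $\chi$ is a character of $E(\F_q)$ and $P$ runs over the points with abscissa $x$. All these examples have the following form.

\begin{definition}
An \emph{algebraic character} on $X(\F_q)$ is a function
\[
\psi(x)=\sum_{y\in Y(\F_q),\ \rho(y)=x}\chi(u(y)),
\]
where $\rho:Y\to X$ is an \'etale morphism, $u:Y\to H$ is a morphism to a connected commutative algebraic group, all defined over $\F_q$, and $\chi$ is a character of $H(\F_q)$. Its \emph{complexity} is at most $C$ if $Y,H,\rho,u$ are described by at most $C$ polynomials of degree at most $C$ in at most $C$ variables. There is no restriction on $\chi$.
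\end{definition}

\subsection{Main results}

Our main theorem says that no other functions are needed.

\begin{theorem}[Inverse Theorem]\label{thm:inverse}
Fix a triple, and let $d=\dim X_1$. There is a constant $C$ such that, whenever $\F_q$ has characteristic at least $C$ and $|f_1|,|f_2|,|f_3|\le1$,
\[
|\Lambda(f_1,f_2,f_3)|^{4^{d+1}}\le C\max_\psi\Bigl|q^{-d}\sum_{x\in X_1(\F_q)}f_1(x)\psi(x)\Bigr|+Cq^{-1/2}.
\]
The maximum is over the algebraic characters of complexity at most $C$.
\end{theorem}

The exponent does not depend on the degrees of the equations. Non-commutative groups do not appear in the conclusion, even if they appear in the equation.

Theorem \ref{thm:inverse} gives a structure theorem for images under rational maps. Call $P\subseteq X(\F_q)$ an \emph{$(M,C)$-wrapper} if there are at most $M$ algebraic characters $\psi_l$ of complexity at most $C$ such that the values $\psi_l(x)$, rounded to the grid $M^{-1}\Z[i]$, determine whether $x\in P$. The name is borrowed from \cite{SS}, where wrappers are built from additive characters.

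\begin{theorem}[Wrapping]\label{thm:wrap}
Let $X$ be a variety of dimension $d$. Let $R:X^n\dashrightarrow W$, $n\ge2$, be a rational map over $\Q$ which is dominant in each variable for generic values of the others. There is a constant $C$ with the following property. If $0<\eps<1/2$, the characteristic is at least $C$ and $q\ge\eps^{-C}$, then for every $A\subseteq X(\F_q)$ there is an $(M,C)$-wrapper $P$ with $M\le\eps^{-C}$ such that
\begin{itemize}
\item $|A\setminus P|\le\eps q^d$;
\item $R(x_1,\dots,x_n)\in R(A)$ for all but at most $\eps q^{nd}$ tuples $(x_1,\dots,x_n)\in P^n$.
\end{itemize}
One set $P$ can be chosen to serve any fixed finite list of such maps.
\end{theorem}

Thus, up to small errors, every dense set can be enlarged to a wrapper without enlarging its image.

For subsets of $\F_p$ we can also say how small the images can be. Let $R\in\Q(x_1,\dots,x_n)$, $n\ge2$, depend on all its variables. Call $R$ \emph{split} if
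\[
(\partial_1R:\dots:\partial_nR)=(\phi_1(x_1):\dots:\phi_n(x_n))
\]
for some $\phi_i\in\Q(t)$. The $\phi_i$ are then unique up to a common constant factor. Given such functions $R_1,\dots,R_m$, let $\phi_{j,i}$ be the functions attached to the split $R_j$. For $\sigma\in(0,1]^m$ put
\[
\Phi(\sigma):=\min_I\prod_{(j,i)\in I}\sigma_j,
\]
where $I$ runs over the sets of pairs for which the $\phi_{j,i}$ are linearly independent over $\Q$.

\begin{theorem}[Growth]\label{thm:growth}
Fix $R_1,\dots,R_m$. There is $c>0$ such that the following holds for all large primes $p$.
\begin{enumerate}
\item[(a)] Let $|A|\ge p^{1-c}$ and $\sigma_j=|R_j(A)|/p$. Then $\sigma_j\gg1$ for every non-split $R_j$, and $|A|\ll\Phi(\sigma)p$.
\item[(b)] Conversely, for any $\sigma\in[1/p,1]^m$ there is $A\subseteq\F_p$ such that $|A|\gg\Phi(\sigma)p$ and $|R_j(A)|\ll\sigma_jp$ for every split $R_j$.
\end{enumerate}
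\end{theorem}

\begin{corollary}
Let $r$ be the dimension of the span of $\phi_1,\dots,\phi_n$ if $R$ is split, and $r=\infty$ otherwise. For $p^{1-c}\le N\le p$,
\[
\min_{|A|=N}|R(A)|\asymp p^{1-1/r}N^{1/r}.
\]
\end{corollary}

The exponent in the lower bound of \cite{SS} is the case $r=n$. The pair $x+y$, $xy$ gives Garaev's inequality $|A+A||AA|\gg p|A|$ \cite{Garaev}, in a shorter range. Our results concern large sets only, and we do not address the conjecture of \cite{SS} on the number of exceptional elements.

\medskip

The closest earlier work is that of Tao \cite{Tao}, which followed Bukh and Tsimerman \cite{BT} and Hart, Li and Shen \cite{HLS}. Tao classified the polynomials in two variables that expand large sets, using repeated Cauchy--Schwarz and his algebraic regularity lemma. See \cite{PS,CL} for further forms of that lemma, and \cite{AC} for certain polynomials in more variables. The mixing theorems of Gowers \cite{Gowers} and of Bourgain and Chang \cite{BC} concern particular triples. These works look for conditions under which an equation is quasirandom. Theorem \ref{thm:inverse} also describes the correlations when it is not. An analogous role is played by abelian embeddings in the work of Bhangale, Khot and Minzer \cite{BKM} on product spaces.

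The use of the group configuration in expansion problems is due to Elekes and Szab\'o \cite{ES} and Hrushovski \cite{Hr}. Commutative groups appear in this way, for sets in general position in characteristic zero, in \cite{BB,CPS}.

The proof of Theorem \ref{thm:inverse} has two main ingredients. The first is that Cauchy--Schwarz either lowers the codimension of the equation or exhibits an abelian group configuration. This identifies the equation only up to finite covers, and over $\F_q$ such covers impose conditions like ``$F(x,y)$ is a square'', which obstruct Fourier analysis. The second ingredient is a ramification argument showing that, after one more application of Cauchy--Schwarz, all remaining covers come from the individual variables.

\medskip
\noindent\textbf{Organization of the paper}
\begin{itemize}
\item \textbf{Section \ref{sec:prelim}} collects facts on independence and point counting.
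\item \textbf{Section \ref{sec:doubling}} studies the Cauchy--Schwarz step and finds the group.
\item \textbf{Section \ref{sec:covers}} deals with the finite covers.
\item \textbf{Sections \ref{sec:inverse}, \ref{sec:wrap} and \ref{sec:growth}} prove Theorems \ref{thm:inverse}, \ref{thm:wrap} and \ref{thm:growth}.
\end{itemize}

\section{Definitions and Preliminary Results}\label{sec:prelim}

\subsection{Notation}
Varieties over $\Q$ are irreducible and quasi-projective, but need not be geometrically irreducible. Each argument involves finitely many varieties and morphisms. We fix models for them over $\Z[1/N]$ and assume that the characteristic of $\F_q$ is large. Implied constants depend only on these data. A function is \emph{$1$-bounded} if its absolute value is at most $1$.

\subsection{Point counting}
A variety of dimension $e$ and bounded degree over $\overline\F_q$ has $O(q^e)$ points with coordinates in $\F_q$. Hence replacing $Z$ by a dense open subset changes $\Lambda$ by $O(1/q)$ on $1$-bounded functions, and we do this freely. A geometrically irreducible variety over $\F_q$ of dimension $e$ and bounded complexity has $q^e+O(q^{e-1/2})$ points \cite{LW}. A definable subset of bounded complexity of such a variety has either $\gg q^e$ or $O(q^{e-1})$ points \cite{CDM}.

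\subsection{Independence}
We work in a large algebraically closed field of characteristic zero. For a tuple $a$, let $\acl(a)$ be the algebraic closure of $\Q(a)$, let $\dim a$ be its transcendence degree, and put
\[
I(a;b):=\dim a+\dim b-\dim(a,b).
\]
We write $a\perp_cb$ for algebraic independence over $c$. A product of fields means their compositum. For an algebraic group $G$ over $\Qb$ we abbreviate $G(\acl(a))$ to $G(a)$. The following facts are standard.

\begin{enumerate}
\item[(I1)] If $a\perp_cb$, then $\acl(a,c)\cap\acl(b,c)=\acl(c)$.
\item[(I2)] If $c\subseteq\acl(a)\cap\acl(b)$, then $\dim c\le I(a;b)$, with equality if and only if $a\perp_cb$.
\item[(I3)] If $K$ is algebraically closed, there is a smallest algebraically closed $K_0\subseteq K$ with $a\perp_{K_0}K$, the \emph{base} of $a$ over $K$. It is the algebraic closure of the field of definition of the locus of $a$ over $K$, and $\dim K_0\ge I(a;K)$.
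\item[(I4)] (Specialization.) Let $K\subseteq E$ be algebraically closed and $t\perp_KE$. A constructible condition over $E$ which holds for $t$ holds for some tuple from $K$. In particular, for a subfield $E_0\subseteq E$ and algebraically closed fields $K\subseteq K_i\subseteq E$,
\[
E\cap E_0\acl(K_1,t)\cdots\acl(K_s,t)=E_0K_1\cdots K_s.
\]
\end{enumerate}
For (I4), note that the locus of $t$ over $E$ is defined over $K$ and that its $K$-points are dense. Compare \cite[Lemma 1.5]{dPKM}.

\subsection{Triples and relations}
We describe a triple $T$ by a generic point $\eta$ of $Z$ and its images $x,y,z$, which are pairwise independent tuples from $\Q(\eta)$. Put
\[
\kappa(T):=\dim x+\dim y+\dim z-\dim(x,y,z)=I(x,y;z)\le\dim x,
\]
and let $\|f\|_T$ be the supremum of $|\Lambda(f,f_2,f_3)|$ over all $1$-bounded $f_2,f_3$. The triple is \emph{tight} if $\acl(x,y)\cap\acl(z)$ has dimension $\kappa(T)$.

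A \emph{relation} on $T$ is an identity $g_1+g_2+g_3=0$ in a commutative algebraic group $G$ over $\Qb$, with $g_1\in G(x)$, $g_2\in G(y)$, $g_3\in G(z)$.

\begin{definition}
A triple $T$ is \emph{linear} if
\begin{enumerate}
\item[(L1)] it has a relation in which $G$ is connected of dimension $\kappa(T)$ and each $g_i$ is a generic point of $G$;
\item[(L2)] $\Q(\eta)\cap\acl(x,y,z)\subseteq\acl(x)\acl(y)\acl(z)$.
\end{enumerate}
\end{definition}

\subsection{The group configuration}
We use \cite[Theorem 4.6]{CPS} for four elements; see also \cite[Theorem C.2]{BHM}. In algebraically closed fields it reads as follows.

\begin{gctheorem}
Let $a_1,\dots,a_4$ be tuples, any three independent and each algebraic over the other three. Suppose that, for each partition into two pairs, the pairs are independent over the intersection of their algebraic closures. Then there are an algebraically closed field $K$ independent of $(a_1,\dots,a_4)$, a connected commutative algebraic group $G$ over $K$, and generic points $g_i$ of $G$ such that $g_i$ is interalgebraic with $a_i$ over $K$ and $g_1+\dots+g_4=0$.
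\end{gctheorem}

By (I4), applied to the parameters that define $G$ and the correspondences, we may take $K=\Qb$.

\section{Doubling}\label{sec:doubling}

A \emph{double} of $T$ is a quadruple $Q=(x,y,x',y')$, together with the point $(\eta,\eta')$. Here $\eta'$ is conjugate to $\eta$ over $\Q(z)$, we require $\eta\perp_z\eta'$, and $x',y'$ are the images of $\eta'$. Up to conjugacy $T$ has finitely many doubles. They are the generic points of the components of $Z\times_{X_3}Z$ that dominate $Z$ on both sides.

Any three entries of $Q$ are independent. For instance, $x'\perp z$ and $x'\perp_z(x,y)$ give $x'\perp(x,y)$, and $x\perp y$. So $Q$ has three \emph{regroupings}
\[
\bigl(x,y,(x',y')\bigr),\qquad\bigl(x,x',(y,y')\bigr),\qquad\bigl(x,y',(y,x')\bigr),
\]
which are triples with first entry $x$. They have the same value of $\kappa$, denoted by $\kappa(Q)$.

\begin{lemma}\label{lem:double}
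Choose one regrouping $T_Q$ of each double $Q$ of $T$.
\begin{enumerate}
\item[(a)] For $1$-bounded $f$ one has $\|f\|_T^2\ll\max_Q\|f\|_{T_Q}+q^{-1}$.
\item[(b)] $\kappa(Q)\le\kappa(T)$. If equality holds, then $T$ is tight and
\[
\acl(x,y)\cap\acl(z)\subseteq\acl(x',y').
\]
\item[(c)] The first term of a relation on $T_Q$ is also the first term of a relation on $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Shrink $Z$ and $X_3$ so that $X_3$ and $Z\to X_3$ are smooth. Then $Z\times_{X_3}Z$ is the disjoint union of the loci of the doubles, each of dimension $2\dim Z-\dim X_3$. Cauchy--Schwarz in $z$ bounds $|\Lambda(f,f_2,f_3)|^2$ by a constant times the sum, over these loci, of the normalized sums of $f(x)f_2(y)\overline{f(x')f_2(y')}$. Each is at most $\|f\|_{T_Q}$ in absolute value.

(b) Since $(x,y)\perp_z(x',y')$,
\[
\kappa(Q)=I(x,y;x',y')\le I(x,y;z,x',y')=I(x,y;z)=\kappa(T).
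\]
Equality means that $(x,y)\perp_{x',y'}z$, and then (I1) gives the stated inclusion. Also, the base of $(x,y)$ over $\acl(z,x',y')$ then lies in both $\acl(z)$ and $\acl(x',y')$, and it has dimension at least $\kappa(T)$. As $(x',y',z)$ is conjugate to $(x,y,z)$, the triple $T$ is tight.

(c) Let $g_1+g_2+g_3=0$ be a relation on $T_Q$. For the first regrouping, $g_1+g_2\in G(x,y)\cap G(x',y')\subseteq G(z)$, and we are done. Otherwise $g_2\in G(v)$ and $g_3\in G(y,v')$, where $\{v,v'\}=\{x',y'\}$. By (I1),
\[
g_1\in G(x,y)\cap G(y,x',y')\subseteq G(y,z),\qquad g_2\in G(x',y')\cap G(x,y,v')\subseteq G(z,v').
\]
Thus $g_1\in G(z,v')+G(y,v')$. Since $v'\perp(y,z)$, we may specialize $v'$ to a point over $\Qb$ by (I4). This gives $g_1\in G(z)+G(y)$.
\end{proof}

\begin{lemma}\label{lem:group}
Let $Q=(x_1,x_2,x_3,x_4)$ be a double all of whose regroupings are tight. There are a connected commutative algebraic group $G$ over $\Qb$ of dimension $\kappa=\kappa(Q)$ and generic points $g_i\in G(x_i)$ with $g_1+g_2+g_3+g_4=0$.
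\end{lemma}

\begin{proof}
For $\{i,j,l,m\}=\{1,2,3,4\}$ put $c_{ij}=\acl(x_i,x_j)\cap\acl(x_l,x_m)$. It has dimension $\kappa$, and $(x_i,x_j)\perp_{c_{ij}}(x_l,x_m)$ by (I2).

Let $a_i$ be the base of $x_i$ over the algebraic closure of the other three entries. Since $x_i\perp_{x_j,c_{ij}}(x_l,x_m)$, we have $a_i\subseteq\acl(x_j,c_{ij})\subseteq\acl(x_i,x_j)$. This holds for every $j\ne i$, and $x_i,x_j,x_l$ are independent, so $a_i\subseteq\acl(x_i)$ by (I1). By (I2) and (I3), $\dim a_i=\kappa$.

Suppose that $e\in\acl(x_i,w)$, where $e$ and $w$ are algebraic over the other three entries. Then $x_i\perp_{a_i}(w,e)$, and so $e\in\acl(a_i,w)$. Using this to replace the entries one at a time, we get
\[
a_i\subseteq\acl(a_j,a_l,a_m),\qquad c_{ij}\subseteq\acl(a_i,a_j)\cap\acl(a_l,a_m).
\]
Any three of the $a_i$ are independent, so $I(a_i,a_j;a_l,a_m)=\kappa=\dim c_{ij}$. By (I2), the group configuration theorem applies to transcendence bases of $a_1,\dots,a_4$.
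\end{proof}

\section{Finite covers}\label{sec:covers}

We begin with a topological lemma. It is related to Brown's description \cite{Brown} of the intersection of two normal subgroups modulo their commutator, and we prove it directly.

\begin{lemma}\label{lem:top}
Let $H$ be a connected commutative complex algebraic group, and let $D,D'$ be divisors on $H$ with no common component. Put $U=H\setminus D$, $U'=H\setminus D'$ and $W=U\cap U'$. Let $\varphi$ be a homomorphism from $\pi_1(W)$ onto a finite group $\Gamma$, and let $N,N'$ be the normal subgroups generated by the images of the meridians of $D$ and of $D'$.

If $N$ and $N'$ commute, then there are subgroups of finite index $S\subseteq\pi_1(U)$ and $S'\subseteq\pi_1(U')$ such that $\varphi$ is trivial on every loop whose classes lie in $S$ and in $S'$.
\end{lemma}

\begin{proof}
The groups $N$ and $N'$ are the images of the kernels of the surjections $\pi_1(W)\to\pi_1(U')$ and $\pi_1(W)\to\pi_1(U)$. We may pull everything back along the finite covering $[n]:H\to H$, which changes neither $N$ nor $N'$. Since $\Gamma/NN'$ is a quotient of $\pi_1(H)$, we may thus assume that $\Gamma=NN'$. Then $\Delta=N\cap N'$ is central, and $\Gamma/\Delta=N/\Delta\times N'/\Delta$.

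The complement of $U\cup U'$ has complex codimension at least two, so
\[
H^2(U\cup U',\Delta)=H^2(H,\Delta).
\]
As $H$ is homotopy equivalent to a torus, pulling back along $[n]$ with $n=|\Delta|$ kills this group.

Modulo $N'$, the map $\varphi$ gives a homomorphism $\pi_1(U)\to N/\Delta$. Let $\alpha\in H^2(U,\Delta)$ be the obstruction to lifting it to $N$, and define $\alpha'\in H^2(U',\Delta)$ in the same way. On $W$, the class $\alpha+\alpha'$ is the obstruction to lifting $\varphi\bmod\Delta$ to $\Gamma$, so it vanishes. By Mayer--Vietoris, $\alpha$ and $-\alpha'$ are restrictions of one class on $U\cup U'$. After a pullback both vanish, and we obtain lifts $\theta:\pi_1(U)\to N$ and $\theta':\pi_1(U')\to N'$.

Now $\gamma=\varphi\cdot(\theta\theta')^{-1}$ is a homomorphism $\pi_1(W)\to\Delta$. Its Mayer--Vietoris boundary in $H^2(U\cup U',\Delta)$ vanishes after another pullback. Then $\gamma=\gamma_1\gamma_2$, with homomorphisms $\gamma_1:\pi_1(U)\to\Delta$ and $\gamma_2:\pi_1(U')\to\Delta$. Take for $S$ and $S'$ the kernels of $\theta\gamma_1$ and $\theta'\gamma_2$.
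\end{proof}

\begin{proposition}\label{prop:linear}
Let $Q=(x_1,x_2,x_3,x_4)=(x,y,x',y')$ be a double of $T$, all of whose regroupings are tight. Let $Q^*=(x_1,x_3,x_1^*,x_3^*)$ be a double of the regrouping $(x_1,x_3,(x_2,x_4))$. If $\kappa(Q^*)=\kappa(Q)=\kappa(T)$, then the regrouping $(x_1,x_3,(x_1^*,x_3^*))$ of $Q^*$ is linear.
\end{proposition}

\begin{proof}
Let $\kappa$ be the common value, and take $G$ and $g_1,\dots,g_4$ from Lemma \ref{lem:group}. Let $\zeta=(\eta,\eta')$ be the point attached to $Q$, and let $\zeta^*$ be its copy, so that $\zeta\perp_{x_2,x_4}\zeta^*$. Put
\[
F=\acl(x_1^*,x_3^*),\qquad K=\acl(\zeta^*),\qquad h=g_1+g_3=-g_2-g_4.
\]
The point $h$ is generic in $G$, and $h\in G(F)$ by Lemma \ref{lem:double}(b). This gives (L1). By (I2), $(x_1,x_3)\perp_h(x_2,x_4)$, and hence
\begin{equation}\label{eq:indep}
(x_1,x_3)\perp_hK.
\end{equation}
To prove (L2), fix $e\in\Q(\zeta,\zeta^*)\cap\acl(x_1,x_3,F)$.

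\smallskip
\emph{Step 1: removing the auxiliary variables.}
Let $K_0=\acl(g_1+g_2)$. This field has dimension $\kappa$ and lies in $\acl(x_1,x_2)\cap\acl(x_3,x_4)\subseteq\acl(z)$. Since $\kappa(T)=\kappa$, the tuples $(x_1,x_2)$, $(x_3,x_4)$ and $z$ are independent over $K_0$.

Let $t$ consist of $z$, a transcendence basis of $\Q(\eta)$ over $\Q(x_1,x_2,z)$, and one of $\Q(\eta')$ over $\Q(x_3,x_4,z)$. Then $t\perp_{K_0}(x_1,\dots,x_4,K)$ and
\[
\Q(\zeta)\subseteq\acl(x_1,x_2,t)\acl(x_3,x_4,t).
\]
Specializing $t$ by (I4) gives
\begin{equation}\label{eq:e}
e\in\acl(x_1,x_2)\acl(x_3,x_4)K.
\end{equation}

\smallskip
\emph{Step 2: the branch divisors.}
For $i=1,3$ let $w_i\in\A^{n_i}$ be a transcendence basis of $\acl(x_i)$ over $\acl(g_i)$. By \eqref{eq:indep}, the point $(g_1,w_1,w_3)$ is generic over $K$ in the group $H=G\times\A^{n_1}\times\A^{n_3}$. Put $H_i=G\times\A^{n_i}$, and define $\pr_i:H\to H_i$ by
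\[
\pr_1(g,v_1,v_3)=(g,v_1),\qquad\pr_3(g,v_1,v_3)=(h-g,v_3).
\]
Both maps are defined over $F$, and $\pr_i$ sends our generic point to $(g_i,w_i)$.

Let $E$ be the Galois closure of $K(H)(e)$ over $K(H)$. It comes from a cover of $H$ defined over $F$. By \eqref{eq:e}, $E\subseteq E_1E_3$. Here $E_1$ is the pullback under $\pr_1$ of a finite Galois cover of $H_1$ defined over $\acl(x_2)$, and $E_3$ is the pullback under $\pr_3$ of one of $H_3$ defined over $\acl(x_4)$.

Let $\delta$ be a prime divisor of $H$ ramified in $E$. It is defined over $F$, and it is ramified in $E_1$ or in $E_3$. Since $(x_1^*,x_3^*)$ is independent of $x_2$, and also of $x_4$,
\[
F\cap\acl(x_2)=F\cap\acl(x_4)=\Qb.
\]
Therefore, if $\delta$ is ramified in $E_i$, then $\delta=\pr_i^{-1}(\delta_i)$ with $\delta_i$ defined over $\Qb$.

This cannot happen for both values of $i$. Otherwise $\delta=\delta_0\times\A^{n_1+n_3}$, where both $\delta_0$ and $h-\delta_0$ are defined over $\Qb$. As $h$ is generic, $\delta_0$ would be invariant under all translations of $G$, which is impossible for a divisor.

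So the branch locus of $E$ is $D\cup D'$, where $D$ and $D'$ have no common component and are pulled back from divisors over $\Qb$ under $\pr_1$ and $\pr_3$ respectively. Moreover, $E_3$ is unramified along $D$, and $E_1$ is unramified along $D'$.

\smallskip
\emph{Step 3: splitting the cover.}
In $\Gal(E_1E_3/K(H))$, the inertia groups above $D$ fix $E_3$, and those above $D'$ fix $E_1$. The subgroups fixing $E_3$ and $E_1$ are normal and meet trivially, so they commute. Hence the normal subgroups of $\Gal(E/K(H))$ generated by inertia above $D$ and above $D'$ commute. By purity of the branch locus, $E$ is \'etale outside $D\cup D'$.

Embed $K$ in $\C$. Finite \'etale covers in characteristic zero are unchanged by extension of the algebraically closed ground field, and they correspond to finite topological covers. By Lemma \ref{lem:top}, $E$ lies in the compositum of a finite \'etale cover of $H\setminus D$ and one of $H\setminus D'$.

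The variety $H\setminus D$ is the product of an affine space and an open subset of $H_1$ defined over $\Qb$. So its finite \'etale covers come from covers of that open subset over $\Qb$, and their function fields lie in $\acl(x_1)K$. The same argument applies to $H\setminus D'$ and $x_3$. Thus $e\in\acl(x_1)\acl(x_3)K$.

Finally, $K\perp_F(x_1,x_3)$ by \eqref{eq:indep}, and $e\in\acl(x_1,x_3,F)$. By (I4), $e\in\acl(x_1)\acl(x_3)F$. This is (L2).
\end{proof}

\section{Proof of the Inverse Theorem}\label{sec:inverse}

We first show that Fourier analysis applies to linear triples.

\begin{proposition}\label{prop:fourier}
If $T$ is linear and $f$ is $1$-bounded, then
\[
\|f\|_T\ll\max_\psi\Bigl|q^{-\dim X_1}\sum_xf(x)\psi(x)\Bigr|+q^{-1/2},
\]
where $\psi$ runs over algebraic characters of bounded complexity. If $\kappa(T)=0$, then $\psi$ runs over a list of $O(1)$ algebraic characters with trivial group.
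\end{proposition}

\begin{proof}
Write $x_1,x_2,x_3$ for the entries, $d_i=\dim x_i$ and $\kappa=\kappa(T)$. Let $f_1=f$, and let $f_2,f_3$ be $1$-bounded. Put $L=\Q(\eta)\cap\acl(x_1,x_2,x_3)$. By (L2), there are finite Galois extensions $M_i$ of $\Q(x_i)$ such that $L\subseteq M:=M_1M_2M_3$ and the coordinates of $g_i$ lie in $M_i$.

\smallskip
\emph{Step 1: choosing the group.}
Over $\Qb$, let $\widetilde G\to G$ be the largest connected finite \'etale cover through which $g_1$ factors as a point over $M_1\Qb$. This cover is an isogeny of commutative groups. Lift $g_1$ accordingly, lift $g_2$ arbitrarily, and let the third term be minus their sum, which is a lift of $g_3$. After enlarging $M_2$ and $M_3$, we may replace $G$ by $\widetilde G$.

Next adjoin to each $M_i$ a Galois number field $k$ which contains the algebraic numbers in $M$ and over which $G$ and the lifts are defined. Let $Y_i$ be a model of $M_i$, finite \'etale and Galois over an open subset of $X_i$. It is geometrically irreducible over $k$. After shrinking, $g_i$ gives a smooth morphism $u_i:Y_i\to G$ over $k$, and $u_1$ does not factor geometrically through a non-trivial connected \'etale cover of $G$.

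\smallskip
\emph{Step 2: irreducibility.}
We claim that
\[
Y:=\{(y_1,y_2,y_3)\in Y_1\times_kY_2\times_kY_3 ~:~ u_1(y_1)+u_2(y_2)+u_3(y_3)=0\}
\]
is geometrically irreducible over $k$. It is smooth over $G\times G$, so the claim may be checked generically. Factor $u_i$ generically as $Y_i\to B_i\to G$, where the first map has geometrically irreducible generic fibre and the second is finite \'etale outside a divisor $D_i$. It suffices to show that, for generic $g\in G$, the fibre product over $G$ of $B_1$ with the image of $B_2$ under $v\mapsto-v-g$ is irreducible.

The divisors $D_1$ and $-D_2-g$ have no common component. In the fundamental group of the complement of their union, consider the normal subgroup generated by the meridians of $D_1$. It acts trivially on the fibre of the second cover. It acts transitively on the fibre of the first, because its orbits define an \'etale cover of $G$ through which $u_1$ factors. So the whole group is transitive on the product of the fibres, and the claim follows.

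Since $\dim Y=d_1+d_2+d_3-\kappa=\dim(x_1,x_2,x_3)$, the variety $Y$ is a model of $M$.

\smallskip
\emph{Step 3: twisting.}
The group $\Sigma=\Gal(M/L)$ acts on each $Y_i$, and it acts freely on $Y$. The quotient $V=Y/\Sigma$ is a model of $L$. As $L$ is algebraically closed in $\Q(\eta)$, the generic fibre of $Z\dashrightarrow V$ is geometrically irreducible. The Lang--Weil estimate on the fibres gives
\[
\Lambda(f_1,f_2,f_3)=q^{-\dim Y}\sum_{V(\F_q)}f_1f_2f_3+O(q^{-1/2}).
\]
Each point of $V(\F_q)$ has $|\Sigma|$ preimages $y\in Y(\overline\F_q)$, and each of these satisfies $\Fr y=\sigma y$ for exactly one $\sigma\in\Sigma$. Each also lies over one of the $O(1)$ homomorphisms $\iota$ from the integers of $k$ to $\overline\F_q$.

Fix $\sigma$ and $\iota$. Let $P_i$ be the set of points $y_i\in Y_i(\overline\F_q)$ over $\iota$ with $\Fr y_i=\sigma y_i$; we may assume that these sets are non-empty. Their points map to $X_i(\F_q)$, and we regard $f_i$ as a function on $P_i$. By Step 2, it remains to bound
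\[
S=\sum_{\substack{y_i\in P_i\\u_1(y_1)+u_2(y_2)+u_3(y_3)=0}}f_1(y_1)f_2(y_2)f_3(y_3).
\]

\smallskip
\emph{Step 4: Fourier analysis.}
All points of $P_i$ are defined over $\F_{q^n}$, where $n=|\Sigma|$. So $u_i$ maps $P_i$ into the finite abelian group $\mathcal G=G_\iota(\F_{q^n})$. Put
\[
F_i(g)=\sum_{y_i\in P_i,\ u_i(y_i)=g}f_i(y_i).
\]
A fibre of $u_i$ has dimension $d_i-\kappa$, so its image in $X_i$ contains $O(q^{d_i-\kappa})$ points over $\F_q$. Hence
\[
\sum_g|F_i(g)|^2\ll q^{d_i-\kappa}|P_i|\ll q^{2d_i-\kappa}.
\]
Orthogonality of the characters of $\mathcal G$, Cauchy--Schwarz and Parseval's identity now give
\[
|S|\ll q^{d_2+d_3-\kappa}\max_{\chi\in\widehat{\mathcal G}}\Bigl|\sum_{y\in P_1}f(y)\chi(u_1(y))\Bigr|.
\]
The set $P_1$ consists of the $\F_q$-points of a component of the twist of $Y_1$ by $\sigma$, which is \'etale over $X_1$. The map $u_1$ induces a morphism over $\F_q$ from this component to the Weil restriction of $G_\iota$ from $\F_{q^n}$, whose group of $\F_q$-points is $\mathcal G$. So the last sum equals $\sum_xf(x)\psi(x)$ for an algebraic character $\psi$ of bounded complexity. Dividing by $q^{\dim Y}$ proves the bound. If $\kappa=0$, then $\mathcal G$ is trivial and each pair $(\sigma,\iota)$ gives one function $\psi$.
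\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
We build a finite tree of triples, all with first entry $x$. Given $T$, apply Lemma \ref{lem:double}(a), and treat each double $Q$ as follows.
\begin{itemize}
\item If $\kappa(Q)<\kappa(T)$, take any regrouping of $Q$ and start again.
\item Otherwise, suppose that some regrouping of $Q$ is not tight. Take it, and apply Lemma \ref{lem:double}(a) once more. By Lemma \ref{lem:double}(b), all its doubles have smaller $\kappa$. Regroup them and start again.
\item Otherwise, take the regrouping $(x,x',(y,y'))$ and apply Lemma \ref{lem:double}(a) once more. For a double $Q^*$ with smaller $\kappa$, regroup and start again. Any other double $Q^*$ has a linear regrouping by Proposition \ref{prop:linear}, and there we stop.
\end{itemize}
Each round uses at most two doublings and either stops or lowers $\kappa$. Initially $\kappa\le d$, so every branch reaches a linear triple after at most $2d+2$ doublings. The tree does not depend on $q$, and all the quantities $\|f_1\|_{T'}$ are $O(1)$. Therefore
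\[
\|f_1\|_T^{4^{d+1}}\ll\max_{T'\text{ a leaf}}\|f_1\|_{T'}+q^{-1}.
\]
Proposition \ref{prop:fourier} completes the proof.
\end{proof}

We record a consequence for use in Section \ref{sec:growth}.

\begin{corollary}\label{cor:norel}
Suppose that the first term of every relation on $T$ is defined over $\Qb$. If $A_i\subseteq X_i(\F_q)$ and $|A_i|=\alpha_iq^{\dim X_i}$, then
\[
\Lambda(1_{A_1},1_{A_2},1_{A_3})\ll\alpha_1\alpha_2\alpha_3+q^{-c},\qquad c=2^{-2d-3}.
\]
\end{corollary}

\begin{proof}
By (L1) and Lemma \ref{lem:double}(c), every leaf of the tree has $\kappa=0$. So only $O(1)$ functions $\psi$ occur. Their values partition $X_1(\F_q)$ into $O(1)$ definable cells of bounded complexity. Let $f$ be obtained by averaging $1_{A_1}$ over each cell. Then $1_{A_1}-f$ is orthogonal to all these $\psi$, so replacing $1_{A_1}$ by $f$ changes $\Lambda$ by $O(q^{-c})$.

Each cell has $\gg q^d$ or $O(q^{d-1})$ points. Thus $f\ll\alpha_1$ outside a set of $O(q^{d-1})$ points, which contributes $O(1/q)$. Finally, $\Lambda(1,1_{A_2},1_{A_3})\ll\alpha_2\alpha_3+q^{-1}$, because $\pi_2$ and $\pi_3$ are independent.
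\end{proof}

\section{Proof of the Wrapping Theorem}\label{sec:wrap}

For each $i$, the variable $x_i$, the tuple of the other variables and the value of $R$ form a triple. We use algebraic characters of the complexity that Theorem \ref{thm:inverse} gives for these triples, and we argue by the usual energy increment.

Let $\delta=\eps^{C_1}$ and $M=\lceil C_2\delta^{-2}\rceil$, with large constants $C_1,C_2$. For a partition $\mathcal B$ of $X(\F_q)$, let $f_{\mathcal B}$ be the average of $1_A$ over its cells. Start from the trivial partition. Suppose that
\[
\Bigl|q^{-d}\sum_x(1_A-f_{\mathcal B})(x)\psi(x)\Bigr|\ge\delta
\]
for some $\psi$. Refine $\mathcal B$ to $\mathcal B'$ according to the values of $\psi$ rounded to $M^{-1}\Z[i]$. The rounded function is bounded, is constant on the cells of $\mathcal B'$, and still has correlation at least $\delta/2$ with $1_A-f_{\mathcal B}$. Hence
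\[
q^{-d}\sum_xf_{\mathcal B'}(x)^2-q^{-d}\sum_xf_{\mathcal B}(x)^2=q^{-d}\sum_x(f_{\mathcal B'}-f_{\mathcal B})(x)^2\gg\delta^2.
\]
So the process stops after at most $M$ steps, at some $f=f_{\mathcal B}$.

No tuple from $A^n$ has its value outside $R(A)$. Replacing $1_A$ by $f$ in one variable at a time, we obtain from Theorem \ref{thm:inverse}
\[
q^{-nd}\sum_{R(x_1,\dots,x_n)\notin R(A)}f(x_1)\cdots f(x_n)\ll(\delta+q^{-1/2})^{4^{-d-1}}.
\]
Choose $C_0$ with $|X(\F_q)|\le C_0q^d$, and put $P=\{x:f(x)\ge\eps/C_0\}$. This set is a wrapper, and $|A\setminus P|\le\eps q^d$. The number of tuples in $P^n$ at which $R$ is undefined or lies outside $R(A)$ is
\[
\ll\bigl(\eps^{-n}(\delta+q^{-1/2})^{4^{-d-1}}+q^{-1}\bigr)q^{nd}.
\]
This is at most $\eps q^{nd}$ once $C_1$, and then $C$, is large enough. The same partition works for any fixed finite list of maps. \qed

\section{Proof of the Growth Theorem}\label{sec:growth}

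\subsection{Non-split functions}
For each $i$, consider the triple formed by $x_i$, the remaining variables and $R$.

\begin{lemma}\label{lem:split}
If each of these $n$ triples has a relation whose first term is not defined over $\Qb$, then $R$ is split.
\end{lemma}

\begin{proof}
Pull back, along the $i$-th relation, an invariant $1$-form on $G$ whose pullback under the first term is non-zero. Comparing the coefficients of $dx_i$ gives
\[
\phi_i(x_i)=\psi_i(R)\,\partial_iR
\]
with non-zero algebraic functions $\phi_i,\psi_i$. Differentiating in $x_j$, $j\ne i$, we find
\[
\frac{\psi_i'}{\psi_i}(R)=-\frac{\partial_i\partial_jR}{\partial_iR\,\partial_jR}.
\]
The right side is symmetric in $i$ and $j$. So all the $\psi_i$ are proportional, and after rescaling $\partial_iR/\partial_jR=\phi_i(x_i)/\phi_j(x_j)$. Substituting a suitable rational number for $x_2$ shows that $\phi_1$ is a constant multiple of an element of $\Q(t)$. After a common rescaling, all $\phi_i$ lie in $\Q(t)$.
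\end{proof}

Let $R$ be non-split, $|A|=\alpha p$ and $|R(A)|=\sigma p$. By Lemma \ref{lem:split}, Corollary \ref{cor:norel} applies to one of the triples. With the sets $A$, $A^{n-1}$ and $R(A)$ it gives
\[
\alpha^n-O(1/p)\ll\alpha^n\sigma+p^{-1/32}.
\]
Hence $\sigma\gg1$ if $\alpha\ge p^{-c}$ and $c<1/(32n)$.

\subsection{Split functions}

\begin{lemma}\label{lem:normal}
If $R$ is split, then $R=h(u_1(x_1)+\dots+u_n(x_n))$, where $h$ and the $u_i$ are non-constant rational maps over $\Q$, and the sum is taken in a group $G$ which is $\mathbb G_a$ or a one-dimensional torus. Moreover, $u_i^*\omega_G=\phi_i(t)\,dt$ for an invariant form $\omega_G$ defined over $\Q$.
\end{lemma}

\begin{proof}
By the generalized L\"uroth theorem, $R=h(R_0)$ with $\Q(R_0)$ algebraically closed in $\Q(x_1,\dots,x_n)$. We have $dR_0=\lambda\omega$, where $\omega=\sum\phi_i(x_i)\,dx_i$ is closed. So $d\lambda\wedge dR_0=0$, and therefore $\lambda\in\Q(R_0)$. Thus $\omega=R_0^*\omega_G$ for a rational form $\omega_G$ on $\PP^1$.

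On any prime divisor of $(\PP^1)^n$ some coordinate $x_i$ is non-constant, so $\omega$ does not vanish along it. Hence $\omega_G$ has no zeros, and it has one double pole or two simple poles. Let $G$ be the complement of the poles, with origin $R_0(a)$ for a general point $a\in\Q^n$. This is a group of the stated kind, with invariant form $\omega_G$.

Put $u_i(t)=R_0(a_1,\dots,a_{i-1},t,a_{i+1},\dots,a_n)$. The maps $R_0$ and $\sum u_i(x_i)$ pull $\omega_G$ back to the same form and agree at $a$, so they are equal.
\end{proof}

For a pair $e=(j,i)$ with $R_j$ split, write $G_e$ and $u_e$ for the group and the map given by this lemma, and put $\sigma_e=\sigma_j$. We discard the $O(1)$ points of $\F_p$ at which some $u_e$ is not a regular map to $G_e$. The sumset $S_j=\sum_iu_{j,i}(A)$ then satisfies
\begin{equation}\label{eq:S}
|R_j(A)|\le|S_j|\ll|R_j(A)|+1.
\end{equation}

\subsection{The upper bound for $|A|$}
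Let the functions $\phi_e$, $e\in I$, be linearly independent. We claim that
\begin{equation}\label{eq:weil}
\sum_x\prod_{e\in I}\chi_e(u_e(x))\ll\sqrt p
\end{equation}
for all but $O(1)$ tuples of characters $\chi_e$ of $G_e(\F_p)$.

The summand is the trace function of a rank one sheaf of bounded conductor. By Weil's theorem \cite{Deligne}, the bound holds unless this sheaf is geometrically trivial. In that case the additive part $\sum\xi_eu_e$ is constant, so all $\xi_e$ vanish. After identifying the tori with $\mathbb G_m$ geometrically, the local monodromy at a point $v$ is $\prod\chi_e^{\ord_vu_e}$. The matrix $(\ord_vu_e)$ has full rank, since the forms $du_e/u_e$ are independent. So the orders of the $\chi_e$ divide a fixed non-zero minor. This proves the claim.

We now use a majorant of small Wiener norm, in the spirit of \cite{SS}. For $e=(j,i)$ put
\[
B_e=\sum_{i'\ne i}u_{j,i'}(A),\qquad f_e(y)=\frac1{|B_e|}\sum_{b\in B_e}1_{S_j}(y+b).
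\]
Then $f_e\ge0$, and $f_e=1$ on $u_e(A)$. Its normalized Fourier coefficients are $O(\sigma_e)$ by \eqref{eq:S}. By Cauchy--Schwarz and Parseval, the sum of their absolute values is at most $\sqrt{|S_j|/|B_e|}\ll\alpha^{-1/2}$, where $|A|=\alpha p$. Expanding and using \eqref{eq:weil}, we get
\[
|A|\ll\sum_x\prod_{e\in I}f_e(u_e(x))\ll p\prod_{e\in I}\sigma_e+\alpha^{-|I|/2}\sqrt p.
\]
The last term is $o(|A|)$ if $c<1/(|I|+2)$. This completes the proof of (a).

\subsection{The construction}
Order the pairs $e$ by increasing $\sigma_e$, and choose a basis $I$ of the span of the $\phi_e$ greedily. Then every $\phi_e$ is a rational combination of functions $\phi_{e'}$ with $e'\in I$ and $\sigma_{e'}\le\sigma_e$.

If $G_e=\mathbb G_a$, the form $\phi_e\,dt$ is exact. If $G_e$ is a torus with splitting field $\Q(\sqrt D)$, $D$ squarefree, the form has simple poles and residues in $\sqrt D\,\Q$. Square roots of distinct squarefree integers are linearly independent over $\Q$. So the combination involves only those $e'$ with $G_{e'}\cong G_e$. Identifying isomorphic groups and clearing denominators, we obtain
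\begin{equation}\label{eq:rel}
Nu_e=\sum_{e'\in I,\ \sigma_{e'}\le\sigma_e}n_{e,e'}u_{e'}+\mathrm{const}
\end{equation}
with fixed integers $N\ne0$ and $n_{e,e'}$.

Each of the groups of $\F_p$-points is cyclic; fix a generator for each. For $e\in I$ let $J_e$ be a random translate of an interval of length $\lceil\sigma_e|G_e(\F_p)|\rceil$, and put
\[
A=\{x ~:~ u_e(x)\in J_e\text{ for all }e\in I\}.
\]
For some choice of the translates, $|A|\gg p\prod_{e\in I}\sigma_e\ge\Phi(\sigma)p$. By \eqref{eq:rel}, the dilate of $S_j$ by $N$ lies in an interval of length $O(\sigma_jp)$. Hence $|R_j(A)|\le|S_j|\ll\sigma_jp$. This proves (b). \qed

\end{document}
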